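\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\K}{{\cal K}}
\newcommand{\Ov}{{\cal O}_v}
\newcommand{\hd}{\hat d}
\newcommand{\head}[1]{\medskip\noindent{\it #1}}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\medskip}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf Griffiths' Defect Relation for Entire Curves}
\centerline{\bf through Almost Every Point of a Projective Manifold}

\bigskip
In this paper we prove the defect relation conjectured by Griffiths, on every projective manifold, for all entire curves which do not lie in a fixed set of measure zero. An entire curve is a nonconstant holomorphic map from $\bf C$. We write $m(r,f,D)$ for the proximity function and $T(r,f,L)$ for the characteristic function.

\head{Main Theorem.} Let $X$ be a complex projective manifold and $D$ a reduced divisor with simple normal crossings, possibly empty. There is a set $E\subset X$ of Lebesgue measure zero such that
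$$
\liminf_{r\to\infty}\frac{m(r,f,D)}{T(r,f,L)}\leq\inf\{t\in{\bf R}:K_X+tL\hbox{ is big}\}
$$
for every ample line bundle $L$ and every entire curve $f:{\bf C}\to X$ whose image is not contained in $E$.

\medskip
No condition is imposed on the growth of $f$ or on its jets. The manifold and the divisor need not be generic.

\head{Corollary 1.} In a projective manifold of general type, the union of all entire curves has measure zero. The same holds in $X-D$ whenever $D$ is an ample divisor with simple normal crossings and $K_X+D$ is big.

\head{Corollary 2.} Let $D_1,\dots,D_q$ be hypersurfaces of degrees $d_1,\dots,d_q$ in ${\bf P}_n$ whose sum has simple normal crossings. For almost every point of ${\bf P}_n$, the defects of every entire curve through that point satisfy $\sum_jd_j\,\delta(f,D_j)\leq n+1$.

\head{Corollary 3.} Let $K_X$ be pseudoeffective and $D$ an ample divisor with simple normal crossings. For almost every point of $X$, every entire curve through that point has defect zero for $D$.

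\medskip
The conjectures of Griffiths [Gr72] and of Green--Griffiths [GG79], in their strong forms, predict algebraic exceptional sets. We do not prove that. The Main Theorem does not exclude a Zariski dense entire curve which lies inside $E$.

\medskip
Carlson and Griffiths [CG72] proved the defect relation for equidimensional maps. For curves, Siu and Yeung [SY97] showed that ample divisors of abelian varieties have defect zero, and Noguchi, Winkelmann and Yamanoi [NWY08] treated semi-abelian varieties. Corollary 3 is the counterpart of the theorem of Siu and Yeung on manifolds with no group structure. Ru's theorem [Ru09] bounds the sum of the defects by $n+1$, without the factors $d_j$. Huynh, Vu and Xie [HVX19] treated generic hypersurfaces of very high degree. McQuillan [McQ98] proved the degeneracy of entire leaves of foliations on surfaces of general type. Very recently Guo, Hou and Xie [GHX26b, GHX26c] proved both conjectures for all surfaces.

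On an arbitrary manifold of general type of higher dimension much less is known. There is no dominant holomorphic family of entire curves [KO75], and every entire curve satisfies a differential equation [De11]. The entire leaves of a single foliation by curves fill a pluripolar set [Br10]. These results leave open the possibility that an entire curve passes through every point. Corollary 1 rules this out.

\medskip
The proof has an algebraic and an analytic part. In \S\S1--4 we show that any failure of the defect relation is carried by the conormal bundle of an algebraic foliation on a space of jets. The foliation may have any rank and any singularities. To finish we need normal vector fields of small growth along the curve. They cannot be found by differentiating a family, because the curves through a set of positive measure need not vary even continuously. We therefore replace each leaf by algebraic hypersurfaces which osculate it to a high order. These depend on a fixed finite number of parameters, and the logarithm of their degree is small compared with the characteristic function. In \S5 a quantitative Sard argument shows that they move slowly over almost every point of $X$. In \S6 their motion gives normal vector fields which are almost holomorphic, and these suffice for a Schwarz lemma. The singularities of the foliation are never resolved.

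\medskip
Several ideas come from earlier work. Proposition 1 is a form of Demailly's theorem [De11]. Its proof, by one auxiliary polynomial with nearly equal row degrees in finitely many frames, follows the plan described in [GHX26c, \S1.4], where it is related to the Witt jets of [OA26]. Step 2 of Proposition 2 adapts the algebraicity argument of Bost [Bo01], Bogomolov--McQuillan [BM16] and Campana--P\u aun [CP19]. Lemma 5 is familiar in control theory [AMP95]. Measures on valuations are used as in [BDHS24]. The quantitative Sard theorem goes back to Yomdin [Yo83]. The idea of extracting variations of small growth from a set of positive measure appears, for varying equations, in [GHX26a].

\sect{\S1. Degrees of spaces of differentials}

Let $n=\dim X$. Fix a countable algebraically closed field $k\subset{\bf C}$ over which $X$ and the components of $D$ are defined. Every numerical class of line bundles on $X$ is then defined over $k$. Let $\K$ be a field with a $k$-derivation $\partial x=x'$. We assume that $\K$ is generated by $k(X)$, an element $z$ with $z'=1$, and their derivatives. In particular $\K$ is countable.

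A {\it valuation} is a real valuation of $\K$ trivial on $k$. We write it as an absolute value $|x|_v$ with ring $\Ov$. A {\it tropical function} is one obtained from finitely many functions $\log|x|$, $x\in\K^*$, by maxima and rational linear combinations. A {\it model} is a smooth projective $k$-variety $Z$ with $k(Z)\subset\K$. A divisor $B$ on a model gives a tropical function $\lambda_B(v)=-\log|g|_v$, where $g$ is a local equation of $B$ at the center of $v$.

Call $v$ {\it admissible} if $|z|_v\leq1$ and $\partial\Ov\subset\Ov$. In \S\S1--3 we fix a measure $dv$ on the admissible valuations for which each $\log|x|_v$ is integrable and
\begin{equation}
\int\log|x|_v\,dv=0\qquad(x\in\K^*).\label{pf}
\end{equation}

\head{Lemma 1.} An admissible valuation has one of two types.

(I) $|x'|\leq|x|$ for all $x$.

(II) It is discrete, with a uniformizer $\pi$ such that $|\pi'|=1$.

\head{Proof.} We have $|x'/x|\leq\max(|x|,|x|^{-1})$. For $c\geq1$ the elements with $|x'/x|\leq c$ form a group which contains the units. If the value group is trivial or dense, this group is $\K^*$ for every $c>1$, which gives (I). In the discrete case either $|\pi'|\leq|\pi|$, which gives (I), or $|\pi'|=1$. Q.E.D.

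\medskip
A {\it normed space} is a subquotient $G$ of some $\K^p$, with the norms induced by the maximum norms. For a basis $g_1,\dots,g_q$ put
$$
\deg G=-\int\log\|g_1\wedge\dots\wedge g_q\|_v\,dv .
$$
The degree is additive in exact sequences. Subspaces of $\K^p$ have degree at most $0$, and quotients have degree at least $0$. Let $\mu_{\max}(G)$ be the supremum of $\deg/\dim$ over nonzero subspaces, and $\mu_{\min}(G)$ the infimum over nonzero quotients. Both are finite. If $\mu_{\max}(G)>c$, a subspace of least dimension with slope greater than $c$ has $\mu_{\min}>c$.

The {\it height} of a linear map $\phi:G\to G'$ is $h(\phi)=\int\log^+\|\phi\|_v\,dv$. Taking determinants gives the usual slope inequalities. If $\phi$ is injective, then $\mu_{\max}(G)\leq\mu_{\max}(G')+h(\phi)$. If it is surjective, then $\mu_{\min}(G)\leq\mu_{\min}(G')+h(\phi)$. If it is nonzero, then $\mu_{\min}(G)\leq\mu_{\max}(G')+h(\phi)$.

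Let $\Omega=\Omega_{\K/k}$. For a finite set $S\subset\K^*$ let $\Omega_S$ be the span of the forms $d\log x$, $x\in S$, normed as a quotient of $\K^S$. Its subquotients inherit {\it $S$-norms}, which decrease when $S$ grows. We always take $S$ so large that the spaces considered lie in $\Omega_S$. Let $\varrho$ be the wedge product of a basis of $\ker(\K^S\to\Omega_S)$. If $\gamma\in\bigwedge^q\Omega_S$ is decomposable and $\tilde\gamma$ is a decomposable lift, then
\begin{equation}
\|\gamma\|_S=\|\varrho\wedge\tilde\gamma\|/\|\varrho\|.\label{plu}
\end{equation}
Thus $\log\|\gamma\|_S$ is tropical.

\head{Lemma 2.} (a) $\mu_{\max}(G\otimes G')\leq\mu_{\max}(G)+\mu_{\max}(G')$.

(b) Let $F\subset\K$ be finitely generated over $k$. For each $S$ there is a finite $S'\subset F^*$ such that $\|\cdot\|_{S'}\leq\|\cdot\|_S$ on $\K\,dF$.

\head{Proof.} (a) Given a subspace of $G\otimes G'$, choose a model on which this subspace, $G$ and $G'$ come from subquotient bundles of trivial bundles. The functional $B\mapsto\int\lambda_B\,dv$ vanishes on principal divisors and is nonnegative on effective divisors. It therefore defines a movable curve class. For slopes with respect to a movable class on a projective manifold, $\mu_{\max}$ is additive under tensor products of vector bundles [GKP16, Theorem 4.2]. Maximal destabilizing subsheaves are defined over $k$ by uniqueness. The degree of a subsheaf is at most the degree of its generic fiber as a normed space. This proves (a).

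(b) Weak toroidalization [ADK13] gives a toroidal morphism $(Z,B)\to(Z',B')$ between models of $F(S)$ and $F$, with simple normal crossing boundaries, such that $B$ contains the zeros and poles of the elements of $S$. The pullback of $\Omega_{Z'}(\log B')$ is then a subbundle of $\Omega_Z(\log B)$. Hence the $S$-unit ball of $\K\,dF$ lies in $\Omega_{Z'}(\log B')\otimes\Ov$. Take for $S'$ the coordinates adapted to $B'$ in a finite affine cover of $Z'$. Q.E.D.

\medskip
Let $N\subset\Omega$ be the kernel of the contraction $dx\mapsto x'$, and put $N_S=N\cap\Omega_S$. The Lie derivative $\partial$ acts on $N$. For $x\in\K$ and $\omega\in N$ put
$$
\hd x=dx-x'dz\in N,\qquad \hd\omega=d\omega-dz\wedge\partial\omega\in\textstyle\bigwedge^2N .
$$
Then $\hd$ commutes with $\partial$, and $\hd\hd x=0$. Let $N_v$ be the union over $S$ of the unit balls of $N_S$ at $v$.

\head{Lemma 3.} For admissible $v$ we have $\hd\Ov\subset N_v$, $\partial N_v\subset N_v$ and $\hd N_v\subset\bigwedge^2N_v$.

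\head{Proof.} The first inclusion follows from $dx=x\,d\log x$. Let $\omega=\sum a_x\,d\log x\in N$ with $a_x\in\Ov$. Then
$$
d\omega=\sum da_x\wedge d\log x,\qquad\partial\omega=\sum a_x'\,d\log x-\sum\frac{x'}x\,da_x .
$$
In type (I) this gives $\partial\omega\in N_v$. In type (II) write $|x|=|\pi|^{e_x}$, so that $x'/x\in e_x\pi'/\pi+\Ov$. Since $\omega\in N$, the element $b=\sum e_xa_x$ lies in $\pi\Ov$. The only term in doubt is $(\pi'/\pi)\,db=(b\pi'/\pi)\,d\log b$, and its coefficient is in $\Ov$. The third inclusion follows from the second and the formula for $d\omega$. Q.E.D.

\medskip
We use Lemma 3 as follows. Suppose that one of these operators induces a $\K$-linear map from a fixed normed space to a space with $S$-norms. At each $v$ the norm of the map decreases with $S$ and is eventually at most $1$. By dominated convergence, {\it its height tends to $0$ as $S$ exhausts $\K^*$}.

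\sect{\S2. An auxiliary jet polynomial}

\head{Proposition 1.} Let $k(z)\subset F_-\subset F\subset\K$ be finitely generated fields with $\partial F_-\subset F$ and $F=F_-(e_1,\dots,e_r)$, $r\geq1$. Suppose that the derivatives $e_i^{(j)}$, $j\geq1$, are algebraically independent over $F$. Then $\K\hd F/\K\hd F_-$ has degree at most $0$ for every $S$-norm.

\medskip
The quotient is isomorphic to $V=\K\,dF/\K\,dF_-$, which has the basis $de_1,\dots,de_r$. A {\it frame} is a tuple $u\in(F^*\otimes{\bf Q})^r$ such that the $d\log u_i$ form a basis of $V$. Let $\det u\in F^*$ be the determinant of this basis with respect to the $de_i$. Although $u_i$ may involve fractional powers, $|u_i|_v$ and $u_i^{(j)}/u_i\in\K$ are well defined. The latter are free generators of the polynomial ring $F[e_i^{(j)}:j\geq1]$.

\head{Lemma 4.} Given finitely many frames, there is an ample effective divisor $B$ on a model $Z$ of $F$ with the following property. Put $\Gamma(s)=H^0(Z,\lfloor s\rfloor B)\subset F$. For every $\epsilon>0$ there are an integer $M>0$ and $\Phi\in\K^*$ which, for each of the given frames $u$, is a sum of terms
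$$
(\det u)^{-M}g\prod_{i,j}\bigl(u_i^{(j)}/u_i\bigr)^{\beta_{ij}},\qquad g\in\Gamma(\epsilon M),\quad\sum_j\beta_{ij}\leq(1+\epsilon)M .
$$

\head{Proof.} We use two kinds of generating systems $\theta=(\theta_{ij})$. The first is $\theta_{ij}=u_i^{(j)}/u_i$. The second is $\theta_{ij}=\theta_{i1}^{(j-1)}$, where $(\theta_{i1})$ comes from $(e_i')$ by an invertible affine transformation over $F$. In both cases $\det\theta$ denotes the determinant of the linear part of $(\theta_{i1})$. The given frames are joined by a finite chain of the following moves:

(a) passing between $u_i^{(j)}/u_i$ and $(u_i'/u_i)^{(j-1)}$;

(b) adding an element $a\in F^*$ to one $\theta_{i1}$;

(c) multiplying one $\theta_{i1}$ by $a\in F^*$;

(d) adding $a\theta_{l1}$ to $\theta_{i1}$, where $l\neq i$.

\noindent
For each system in the chain we can write $g'=g_0+\sum g_l\theta_{l1}$ for $g\in F$, where the maps $g\mapsto g_l$ are derivations of $F$. Let $B$ contain their poles, and the zeros and poles of all the elements $a$.

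Take integers $1\ll\ell\ll m$ and put $M=\lfloor m\log\ell/(r\ell)\rfloor$. We consider monomials $\theta^\beta$ in the $\theta_{ij}$ with $j\leq\ell$, of weight ${\rm wt}\,\beta=\sum j\beta_{ij}\leq m$. Put $|\beta_i|=\sum_j\beta_{ij}$ and
$$
{\rm dev}\,\beta=m-{\rm wt}\,\beta+\sum_i\bigl||\beta_i|-M\bigr| .
$$
We claim that for a move from $\theta$ to $\tilde\theta$,
\begin{equation}
(\det\tilde\theta)^{-M}\tilde\theta^\beta=(\det\theta)^{-M}\sum_\gamma g_\gamma\theta^\gamma,\qquad g_\gamma\in\Gamma(C\,{\rm dev}\,\beta+C\,{\rm dev}\,\gamma),\label{move}
\end{equation}
where ${\rm wt}\,\gamma\leq{\rm wt}\,\beta$ and $C\geq1$ is independent of $\ell$ and $m$.

For (a) the coefficients are integers. For the other moves put $\rho(\gamma)=2\,{\rm wt}\,\gamma-\sum|\gamma_i|$. When $\partial$ falls on a variable, it raises $\rho$ by $2$. When it falls on a coefficient, it raises $\rho$ by at most $1$ and the pole order by a bounded amount. So $\tilde\theta_{ij}$ is the sum of its linear leading part and of terms in which $\rho$ falls short of $2j-1$ by some $d\geq1$ and the pole order is $O(d)$. In a term of $\tilde\theta^\beta$ the total shortfall is
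$$
\rho(\beta)-\rho(\gamma)\leq{\rm dev}\,\beta+2\,{\rm dev}\,\gamma .
$$
It remains to count the factors $a$ from the leading parts. In (c) their number differs from $M$ by at most ${\rm dev}\,\beta$ plus the shortfall. In (d) it is at most $|\gamma_l|-|\beta_l|$. This proves (\ref{move}).

Let $W_\theta^\pm$ be the $k$-span of the elements $(\det\theta)^{-M}g\theta^\beta$ with $g\in\Gamma(\epsilon M\pm C\,{\rm dev}\,\beta)$. The dimensions $w^\pm$ of these spaces do not depend on $\theta$. By (\ref{move}), both $W_\theta^-$ and $W_{\tilde\theta}^-$ lie in $W_\theta^+$. Their intersection therefore has codimension at most $w^+-w^-$ in each. If $w^+/w^-$ is close enough to $1$, all the spaces $W^-_\theta$ of the chain have a common nonzero element. This is the required $\Phi$, since only monomials with ${\rm dev}\,\beta\leq\epsilon M$ occur in it.

As $m\to\infty$, the points $y_{ij}=j\beta_{ij}/m$ become uniformly distributed in the simplex $y_0+\sum y_{ij}=1$. The ratio $w^+/w^-$ tends to the ratio of the means of $(1\pm CY/\epsilon)_+^{\dim Z}$, where
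$$
Y=\frac{r\ell}{\log\ell}\,y_0+\sum_i\Bigl|\frac{r\ell}{\log\ell}\sum_j\frac{y_{ij}}j-1\Bigr| .
$$
Represent $y$ by independent exponential variables $E_0,E_{ij}$ divided by their sum. The $p$-th moment of $\sum_jy_{ij}/j$ is that of $\sum_jE_{ij}/j$ divided by $(r\ell+1)\cdots(r\ell+p)$. The variable $\sum_jE_{ij}/j$ has mean $\log\ell+O(1)$, and each of its higher cumulants is bounded. So this moment is asymptotic to $(\log\ell/(r\ell))^p$. The $p$-th moment of $y_0$ is $O(\ell^{-p})$. Hence all moments of $Y$ tend to $0$ as $\ell\to\infty$. Q.E.D.

\head{Proof of Proposition 1.} Call a frame {\it usable} at $v$ if $|u_i^{(j)}/u_i|_v\leq\max(1,|u_i|_v^{-1})$ for all $i,j$. In that case put
$$
\varphi_u(v)=\log|\det u|_v-\sum_i\log\sup_{j\geq0}|u_i^{(j)}/u_i|_v,
$$
and otherwise put $\varphi_u(v)=-\infty$. At each $v$ one of the frames $(e_i^{\pm1})$ is usable. Take a finite list of frames containing these. Lemma 4 gives
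$$
\log|\Phi|_v\leq-M\max_u\varphi_u(v)+\epsilon M\psi(v),
$$
where $\psi$ is tropical and depends only on the list. By (\ref{pf}), and since $\epsilon$ is arbitrary, $\int\max_u\varphi_u\,dv\leq0$. By monotone convergence the same holds for the supremum over all frames.

By Lemma 2(b) we may assume $S\subset F^*$. It now suffices to find, for each $v$, a frame with $-\log\|de_1\wedge\dots\wedge de_r\|_v\leq\varphi_u(v)$. The unit ball in $V$ is the image of the forms $\omega=\sum_{x\in S}a_x\,d\log x\in N$ with $a_x\in\Ov$.

Suppose that $v$ has type (I), or that all elements of $S$ are units. Choose $u_1,\dots,u_r\in S$ whose logarithmic differentials generate the same lattice in $V$ as those of $S$. Then $|u_i^{(j)}/u_i|\leq1$, and this frame works.

Otherwise $v$ has type (II). Write $|x|=|\pi|^{n_x}$ and choose $x_0\in S$ with $n_{x_0}\neq0$. Put $\tau=x_0^{1/n_{x_0}}$ and $\tilde x=x\tau^{-n_x}$. As in Lemma 3,
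$$
\omega=\sum a_x\,d\log\tilde x+b\,d\log\tau,\qquad b\in\pi\Ov .
$$
The elements $\tilde x$ and $\tau/\pi$ are fractional powers of units. Hence $|\tilde x^{(j)}/\tilde x|\leq1$ and $|\tau^{(j)}/\tau|\leq|\pi|^{-1}$. From the forms $d\log\tilde x$ and $\pi\,d\log\tau$ choose a basis of the lattice they generate in $V$. The corresponding frame works. Q.E.D.

\sect{\S3. Positive subspaces are conormal to a foliation}

The space $N$ is a module over the principal ideal domain $\K[\partial]$. It is generated by $\hd x_1,\dots,\hd x_n$, where $x_1,\dots,x_n$ is a transcendence basis of $k(X)$. Its torsion submodule $N_{\rm tor}$ has finite dimension over $\K$, and $N/N_{\rm tor}$ is free.

\head{Lemma 5.} $dN_{\rm tor}\subset N_{\rm tor}\wedge\Omega$.

\head{Proof.} The operator $\hd$ induces a $\K[\partial]$-linear map $N_{\rm tor}\to\bigwedge^2(N/N_{\rm tor})$. Filter the tensor square over $\K$ of the free module by total order. On the associated graded space $\partial$ acts as multiplication by the sum of two indeterminates. So the target has no torsion, and the map is zero. Now use $d\omega=\hd\omega+dz\wedge\partial\omega$. Q.E.D.

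\head{Proposition 2.} If $G\subset N_S$ and $\mu_{\min}(G)>0$, then $G\subset N_{\rm tor}$.

\head{Proof.} Call a finite-dimensional subspace of $N$ {\it $c$-positive} if $\mu_{\min}>c$ for all large $S$. Sums of $c$-positive spaces are $c$-positive. For a subspace $P$ let $P[j]$ be the span of $P,\partial P,\dots,\partial^jP$. The map $\partial:P\to P[1]/P$ is $\K$-linear and surjective, and has arbitrarily small height by Lemma 3. So if $P$ is $c$-positive, then so is each $P[j]$.

Suppose that $G$ is $c$-positive with $c>0$ and is not contained in $N_{\rm tor}$. Put $\epsilon=c/(2n)$. Let $N'$ be the union of all $(-\epsilon)$-positive subspaces. It is a $\K[\partial]$-submodule containing $G$. Put $\bar N=N/N'$ and $\bar N_S=N_S/(N_S\cap N')$.

\head{Step 1. We have $\mu_{\max}(\bar N_S)\leq-\epsilon$ and $\hd N'\subset N'\wedge N$.}

Suppose that $\bar P\subset\bar N_S$ is nonzero with $\mu_{\min}(\bar P)>-\epsilon$. Let $P$ be its preimage in $N_S$, and let $P'$ be a $(-\epsilon)$-positive space containing $N_S\cap N'$. Then $P+P'$ is an extension of $\bar P$ by $P'$, so it is $(-\epsilon)$-positive. This gives $P\subset N'$, a contradiction.

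For $(-\epsilon)$-positive $P$, the linear map $\hd:P\to\bigwedge^2\bar N_S$ has height less than $\epsilon$ when $S$ is large. Its target has $\mu_{\max}\leq-2\epsilon$ by Lemma 2(a). So the map vanishes.

\head{Step 2. Let $\K'=\{x\in\K:\hd x\in N'\}$. Then $N'=\K\hd\K'$.}

The set $\K'$ is a differential subfield containing $k(z)$. We must show that the surjection $\Omega_{\K/\K'}\to\bar N$ is injective. Let $y$ be a finite tuple in $\K$, and let $Y\subset\bar N$ be the span of the $\hd y_i$. It suffices to show that the transcendence degree $d$ of $\K'(y)$ over $\K'$ is at most $\dim Y$.

Let $W^0$ be the space of polynomials over $\K$ of degree at most $m$, with the maximum norm of the coefficients. Let $W^1$ be the kernel of evaluation at $y$. Let $\nabla:W^0\to W^0\otimes\bar N$ apply $\hd$ to the coefficients, and put
$$
W^{j+1}=\{w\in W^j:\nabla w\in W^j\otimes\bar N\}\qquad(j\geq1).
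$$
These spaces decrease to a $\nabla$-stable space $W^\infty$, whose reduced echelon basis has coefficients in $\K'$. Hence $\dim W^0/W^\infty\geq\binom{m+d}d$.

Put $Q_j=W^j/W^{j+1}$. The operator $\nabla$ induces linear injections $Q_j\to Q_{j-1}\otimes\bar N$. By Step 1, $\hd$ descends to $\bar N$, and $\nabla^2=0$. So the composite $Q_j\to Q_0\otimes\bar N^{\otimes j}$ is symmetric. Differentiating $w(y)=0$ shows that $Q_1$ maps into $Q_0\otimes Y$. Therefore $\dim Q_j\leq\dim{\rm Sym}^jY$.

For large $S$ the injections have height at most $\epsilon/2$. By Step 1 and Lemma 2(a),
$$
\mu_{\max}(Q_j)\leq\deg Q_0-j\epsilon/2\leq Cm-j\epsilon/2,
$$
where $C>0$ depends only on $y$. Since $\sum\deg Q_j=\deg W^0/W^\infty\geq0$, the indices $j\leq4Cm/\epsilon$ account for at least half of $\dim W^0/W^\infty$. This dimension is thus $O(m^{\dim Y})$, and $d\leq\dim Y$.

\head{Step 3. The contradiction.}

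Choose finitely many elements of $\K'$ whose differentials generate the module $N'$. Let $F_j$ be generated over $k(z)$ by their derivatives of order at most $j$, and put $N_j=\K\hd F_j$. The dimensions of $N_{j+1}/N_j$ decrease to a limit $r\leq n$. Since $G$ is not torsion, $r\geq1$.

For large $j$ let $e$ be a transcendence basis of $F_j$ over $F_{j-1}$. Differentiating minimal equations gives $\partial F_j\subset F_j+\sum F_je_i'$. Hence $F_{j+i}=F_j(e',\dots,e^{(i)})$, and these generators are algebraically independent over $F_j$ by counting transcendence degrees. So Proposition 1 applies to $F_j\subset F_{j+1}$ for all large $j$. After renumbering we have $G\subset N_0$ and $\deg(N_j/N_0)\leq0$ for all $j$ and $S$.

Choose a $(-\epsilon)$-positive $P$ and an index $l$ with $N_0\subset P\subset N_l$. Choose $C>0$ such that $N_0$ is $(-C)$-positive. Then so is every $N_j=N_0[j]$. Consider
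$$
N_0\subset N_0+G[j]\subset P[j]\subset N_{j+l}.
$$
The three successive quotients are quotients of $G[j]$, $P[j]$ and $N_{j+l}$. The first has dimension at least $j-\dim N_0$. The last has dimension at most $rl$, because $N_j\subset P[j]$. For large $S$ we get
$$
0\geq\deg(N_{j+l}/N_0)\geq c(j-\dim N_0)-\epsilon r(j+l)-Crl .
$$
This is false for large $j$. Q.E.D.

\sect{\S4. A pointwise inequality for jets}

Let $L$ be very ample and defined over $k$, and let $t\geq0$ be a rational number such that $K_X+tL$ is big. Embed $X$ in ${\bf P}_\nu$ by $L$. Choose affine coordinates $x_1,\dots,x_\nu$ of which the first $n$ are algebraically independent. Put $\lambda=\log\max(1,|x_1|,\dots,|x_\nu|)$ and
$$
\lambda^\sharp_S=\log^+|z|+\sum_{x\in S}\log^+\frac{|x'|}{\max(1,|x|)^2},\qquad
\lambda^\flat_S=\log^+|z|+\sum_{x\in S}\log^+\Bigl|\frac{x'}x\Bigr| .
$$

\head{Proposition 3.} There are a finite set $S$, an element $\Phi\in\K^*$, integers $a,C\geq0$, and finitely many nonzero decomposable elements $\gamma_j$ of exterior powers of $N_{\rm tor}\cap\K\,dk(X)$, such that at every valuation
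\begin{equation}
\log|\Phi|+\sum_j\log\|\gamma_j\|_S+\lambda\leq at\lambda+\min\{C\lambda_S^\sharp,\ C\lambda_S^\flat-a\lambda_D\}.\label{main}
\end{equation}
We may take $at$ to be an integer.

\head{Proof.} Consider the countable family of pairs of tropical functions
$$
(\log|x|,\log|x|),\quad(-\log\|\gamma\|_S,-\log\|\gamma\|_S),\quad(\lambda^\sharp_S,\lambda^\flat_S),\quad(t\lambda,\,t\lambda-\lambda_D),
$$
where $x\in\K^*$ and $\gamma$ is as in the statement. It suffices to show that a finite nonnegative rational combination of them dominates $(\lambda,\lambda)$. One then clears denominators and takes the union of the sets $S$. Suppose that there is no such combination.

On a model where the divisors of all functions in a finite subfamily have normal crossings, the tropical functions are piecewise linear on finitely many rational cones. So domination need only be tested at finitely many valuations with rational values. Farkas' lemma gives two finitely supported measures $dv_1,dv_2$ such that $\int\lambda\,(dv_1+dv_2)=1$ and
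\begin{equation}
\int\varphi_1\,dv_1+\int\varphi_2\,dv_2\leq0\label{far}
\end{equation}
for every pair $(\varphi_1,\varphi_2)$ in the subfamily.

Put $h(x)=\int\log^+|x|\,(dv_1+dv_2)$. We have $h(x_i)\leq1$, and $h(xy)$ and $h(x+y)$ are at most $h(x)+h(y)$. For large subfamilies (\ref{far}) also gives $h(z)=0$, $h(1/x)=h(x)$ and $h(x')\leq2h(x)$. Enumerate $\K^*=\{g_1,g_2,\dots\}$. It follows that the integral of $|\log|g_i||$ is eventually bounded by some $C_i\geq1$. Put $\epsilon_i=2^{-i}/C_i$.

For each $J$ take a subfamily large enough for the first $J$ of these bounds, the subfamilies exhausting the whole family. Record each valuation by the vector $(\log|g_i|)_{i\leq J}$, followed by zeros. Rescale each nonzero vector so that $\sum_{i\leq J}\epsilon_i|\log|g_i||=1$, and rescale its mass inversely. We obtain measures of mass at most $1$ on the compact set $\prod_i[-1/\epsilon_i,1/\epsilon_i]$. A weak limit is supported on valuations and satisfies (\ref{far}) for the whole family.

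For this limit, $dv=dv_1+dv_2$ satisfies (\ref{pf}) and is carried by admissible valuations. The part $dv_2$ is carried by valuations of type (I). Moreover $\deg L=1$, $\int\lambda_D\,dv_2\geq t$, and every subspace of $N_{\rm tor}\cap\K\,dk(X)$ has degree at most $0$.

Give $\K\,dk(X)$ the norms defined by $\Omega_X(\log D)$. Its degree is $\deg K_X+\int\lambda_D\,dv$. The logarithm of the norm of contraction with $\partial$ is at most $\lambda_D$ at admissible valuations, and at most $0$ at those of type (I). So the kernel $G_0=N\cap\K\,dk(X)$ satisfies
$$
\deg G_0\geq\deg K_X+\int\lambda_D\,dv_2\geq\deg(K_X+tL)>0 .
$$
For large $S$ the $S$-degree of $G_0$ is at least as large. Hence $G_0$ contains a subspace with $\mu_{\min}>0$. By Proposition 2 this subspace lies in $N_{\rm tor}$, a contradiction. Q.E.D.

\medskip
Choose a finitely generated subfield $F\supset k(X)$ of $\K$ over which $N_{\rm tor}$ and everything in (\ref{main}) are defined. Choose a transcendence basis $(y,w)$ of $F$, with $y=(y_1,\dots,y_s)$, such that $N_{\rm tor}$ has a basis
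$$
\omega_l=dw_l-\sum_\alpha\phi_{l\alpha}\,dy_\alpha .
$$
Here $s\geq1$, since $dz\notin N$. By Lemma 5 the vector fields $\xi_\alpha=\partial/\partial y_\alpha+\sum_l\phi_{l\alpha}\,\partial/\partial w_l$ commute. They define a foliation.

Let $U$ be a smooth affine variety with function field $F$ on which $(y,w)$ are \'etale coordinates. Embed it by coordinates $\zeta_1,\dots,\zeta_e$. We arrange that this list is closed under inversion. We also put in it all nonzero functions named so far, including the derivatives of the elements of $S$, the Pl\"ucker coordinates in (\ref{plu}), and the coefficients of each $\gamma_j$ in terms of the $\omega_l$ and in terms of $dx_1,\dots,dx_n$. For $q\in U({\bf C})$ put $|q|=\max|\zeta_i(q)|$.

Tropical functions can be evaluated on $U({\bf C})$ with the usual absolute value. {\it Inequality (\ref{main}) holds there up to an additive constant.} Indeed, take a compactification on which the $\zeta_i$ are locally monomials times units. Then the vector $(\log|\zeta_i(q)|)$ is within a bounded distance of the vector of a monomial valuation.

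Finally, if tangent vectors $\dot q_1,\dots,\dot q_d$ at $q$ satisfy $|d\log x(\dot q_i)|\leq\Lambda$ for $x\in S$, and $\gamma_j$ has degree $d$, then (\ref{plu}) gives
\begin{equation}
|\gamma_j(\dot q_1,\dots,\dot q_d)|\leq C\Lambda^d\|\gamma_j\|_S(q).\label{pair}
\end{equation}

\sect{\S5. The exceptional set}

For a large integer $m$ put $M=\lfloor c_sm^{1+1/s}\rfloor$, where $c_s>0$ is a small constant. For each $l$ there is a nonzero polynomial $P_l(p;y,w_l)$ of degree at most $m$ in $(y,w_l)$, with coefficients in $k[U]$, such that for every $p\in U$
\begin{equation}
\xi^\beta P_l(p;\cdot)\hbox{ vanishes at }p\hbox{ for }|\beta|<M.\label{osc}
\end{equation}
This is because (\ref{osc}) imposes at most $M^s$ linear conditions on $\binom{m+s+1}{s+1}$ coefficients. By Cramer's rule we can take the coefficients to have degree at most $m^C$ in $\zeta(p)$. For $p,q\in U$ define a polynomial in $\eta=(\eta_1,\dots,\eta_s)$ and $\eta_0$ by
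$$
{\bf c}_l(p,q)=P_l\Bigl(p;\ y(q)+\eta,\ w_l(q)+\sum_\alpha\phi_{l\alpha}(q)\eta_\alpha+\eta_0\Bigr).
$$
Let ${\cal Q}_m$ be the list of functions on $U\times U$ consisting of the $\zeta_i(q)$ and the coefficients of all $P_l(p;\cdot)$ and ${\bf c}_l(p,q)$. It has at most $m^C$ members, of degree at most $m^C$.

Given $\Lambda>1$, call a tangent vector $(\dot p,\dot q)$ at $(p,q)$ {\it tame} if
$$
|dQ(\dot p,\dot q)|\leq\Lambda|Q(p,q)|\qquad\hbox{for all }Q\in{\cal Q}_m .
$$
Write $x=(x_1,\dots,x_n)$. Call $p\in U({\bf C})$ {\it good} if for each $i\leq n$ there is $\dot p_i\in T_pU$ with the following properties:

(a) $dx(\dot p_i)$ is the $i$-th unit vector;

(b) $(\dot p_i,\dot p_i)$ is tame;

(c) for every $q\in U({\bf C})$ there is $\dot q\in T_qU$ such that $(\dot p_i,\dot q)$ is tame.

\head{Proposition 4.} There is $C_1$ such that, with $\Lambda=m^{C_1}$, almost every $x^0\in{\bf C}^n$ has the following property. For all large $m$, every $p$ with $|x(p)-x^0|\leq1/\Lambda$ is good.

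\head{Proof.} Call a set {\it simple} if it is defined by a first-order formula in a bounded number of real variables, using at most $m^C$ polynomials of degree at most $m^C$. By cylindrical decomposition [BPR06, Chapter 11], such a set has a description of the same kind without quantifiers, and at most $m^C$ connected components. The constants do not depend on the coefficients, and in particular not on $\Lambda$. A point can be chosen in each nonempty fiber of a simple family by the usual formula, one coordinate at a time. The resulting map is simple, and so is its derivative.

We first show that for a simple real function $g$ of one real variable,
\begin{equation}
{\rm length}\{|g'|>\Lambda|g|\}\leq m^C/\Lambda .\label{one}
\end{equation}
The function satisfies a nonzero equation $\sum a_j(\tau)g^j=0$ of degree $d\leq m^C$. After removal of finitely many points, the set in (\ref{one}) consists of at most $m^C$ intervals on which $g$ is $C^1$ and nonzero. Let one of them contain an interval of length $\rho$. The nonzero $a_j$ have at most $d(d+1)$ complex roots in all. So there is a subinterval of length $\rho/(Cd^3)$ on which each $\log|a_j|$ varies by at most $1$. Comparing the two largest terms of the equation shows that $\log|g|$ is within $\log d$ of some $\frac1{j-i}\log|a_i/a_j|$. On the subinterval, the range of $\log|g|$ therefore has length at most $Cd^3$. Its length is at least $\Lambda\rho/(Cd^3)$. This proves (\ref{one}).

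Let $B_i\subset{\bf C}^n$ be the image under $x$ of the points $p$ for which no $\dot p_i$ exists. It is simple. Take a line parallel to the ${\rm Re}\,x_i$-axis, with parameter $\tau$. Over its points in $B_i$ choose such points $p(\tau)$ by a simple map. The vector $p'(\tau)$ satisfies (a), so it violates (b) or (c). In the first case put $q(\tau)=p(\tau)$. In the second choose, by a simple map, a point $q(\tau)$ at which (c) fails. For all but finitely many $\tau$ both maps are differentiable, and $(p'(\tau),q'(\tau))$ is not tame. Apply (\ref{one}) to the real and imaginary parts of the functions $Q(p(\tau),q(\tau))$. We find that the line meets $B_i$ in length at most $m^C/\Lambda$.

By Fubini's theorem, the part of $\bigcup B_i$ in the ball of radius $m$ has volume at most $m^C/\Lambda$. Thicken it by $1/\Lambda$ in each of the $2n$ real coordinate directions in turn. A simple set meets each line in at most $m^C$ intervals, so the volume remains at most $m^C/\Lambda$. Take $C_1=C+2$ and apply the Borel--Cantelli lemma. Q.E.D.

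\medskip
The null set of Proposition 4 depends only on $U$, its coordinates, and the choice of the polynomials $P_l$. Since $k$ is countable, there are only countably many such data $(U,\zeta,x,y,w,\phi)$, as $\K$, $L$ and $t$ vary. Choose the $P_l$ once for each of them and each $m$. We define $E\subset X$ to be the union of the preimages under $x$ of all these null sets, together with all proper subvarieties of $X$ defined over $k$. It has measure zero.

\sect{\S6. A Schwarz lemma for approximate lifts}

Let $f$ be an entire curve with $f(0)\notin E$, and let ${\bf f}=(f_0,\dots,f_\nu)$ be a reduced representation. Since $f(0)$ lies on no proper $k$-subvariety, $k(X)$ embeds in the field of meromorphic functions. Let $\K$ be the differential field generated by it and the coordinate $z$. We use the objects of \S\S4--5 for this field. The functions $\zeta_i$ define a meromorphic map $g$ from $\bf C$ to $U$. Constants $C$ may now depend on $f$. Let $\Delta_R=\{|z|\leq R\}$.

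The components of $\bf f$ may come extremely close to having common zeros. The osculating hypersurfaces do not see the area concentrated near such points. For this reason we work with approximate lifts, from which that area can be discarded. Fix a small $c>0$. An {\it approximate lift of size $H$ on $\Delta_R$} is a holomorphic map $h:\Delta_R\to{\bf C}^{\nu+1}$ with
$$
\max_{\Delta_R}\|h\|\leq1,\qquad\max_{\Delta_1}\|h\|\geq e^{-H},\qquad\max_{\Delta_1}\|h\wedge{\bf f}\|\leq\exp(-e^{cH}).
$$

\head{Proposition 5.} One can choose $c$ so that, for every small $\theta>0$, there is $C_\theta$ with the following property. Let $R\geq C_\theta$ and $H\geq C_\theta\log R$, and let $h$ be an approximate lift of size $H$ on $\Delta_R$.

(i) If $at=0$, there is an approximate lift of size $\theta H$ on $\Delta_{R-3/H}$.

(ii) If $a>0$ and $h\wedge{\bf f}=0$, there are $r\in[R-2/H,R]$ and $|z_1|\leq1/H$ with $m(r,f,D)+t\log|h_0(z_1)|\leq\theta H$.

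\head{Proof.} Let $J$ be a large integer depending on $\theta$. Put
$$
\Theta=RH,\quad\sigma=e^{c\theta H},\quad\kappa=\sigma^{1/(4J)},\quad m=\lceil\sigma^{5s}\rceil,\quad\Lambda=m^{C_1},\quad\epsilon=e^{-\sigma^3}.
$$
The constants $C$ below do not depend on $c$, $\theta$ or $J$. If $C_\theta$ is large, $\kappa$ exceeds any given power of $\Theta$. If $\theta$ is small, $e^{cH}\geq m^{10}$. A quantity is {\it negligible} if it is at most $\exp(-m^5/C)$.

Put $R_1=R-1/(4H)$ and $R_2=R-1/H$. We use the following standard consequences of the three circles theorem and the Poisson--Jensen formula. Let $u$ be holomorphic with $|u|\leq1$ on $\Delta_{R_1}$.

(A) If $|u|\leq e^{-\beta}$ on $\Delta_2$, then $\log|u|\leq-\beta/\Theta^C$ on $\Delta_{R_2}$.

(B) If $|u(z_1)|\geq e^{-\beta}$ at some $z_1\in\Delta_2$, then $u$ has at most $\Theta^C\beta$ zeros in $\Delta_{R-1/(2H)}$. At points of $\Delta_{R_2}$ whose distance from them is at least $\rho$, where $\rho\leq1$, we have $\log|u|\geq-\Theta^C\beta\log(2/\rho)$ and $|u'/u|\leq\Theta^C\beta/\rho$. Moreover
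$$
\int_{\Delta_{R_2}}\Bigl|\frac{u'}u\Bigr|\frac{dA}{|z-z_1|}\leq\Theta^C\beta .
$$

\head{Step 1. The jets of $h$.}

Write each $\zeta_i$ as a quotient of polynomials in $z$ and the derivatives of $x_1,\dots,x_\nu$, with a common denominator. Substitute $x_j=h_j/h_0$ and multiply by a high power $h_0^d$. We obtain differential polynomials $A_0,\dots,A_e$ in $h$, divisible by $h_0$, with $A_i(\varphi h)=\varphi^dA_i(h)$. Put $\tilde g=(A_i/A_0)$. We arrange that its $x_j$-coordinate is $h_j/h_0$. On $\Delta_{R_1}$ we have $|A_i|\leq\Theta^C$.

By the three circles theorem, on $\Delta_7$ we have
\begin{equation}
h=\varphi{\bf f}+O(\exp(-m^{10}/C))\label{close}
\end{equation}
for a holomorphic function $\varphi$. Hence $\max_{\Delta_2}|A_i|\geq e^{-CH}$. By (\ref{close}) and (A), every fixed homogeneous differential relation satisfied by $\bf f$ holds for $h$ on $\Delta_{R_2}$ with negligible error. This applies to the equations of $U$. It also applies to the relations which say that one coordinate is the derivative of another.

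\head{Step 2. A bound for the derivative.}

Let $W$ be the Segre product of the pairs $(A_0,A_i)$ with $\zeta_i\in S$. Divide it by a power of $\Theta$ so that $\|W\|\leq1$ on $\Delta_{R_1}$. Let $\cal R$ be the annulus $4\leq|z|\leq R_2$. Starting from $W_0=W$, define
$$
W_{i+1}=(W_i-W_i(z_i^*))/b_i ,
$$
where $z_i^*$ minimizes $\|W_i\|$ on $\cal R$, and $b_i$ is the Blaschke factor of $\Delta_{R_1}$ with zero $z_i^*$. By minimality,
\begin{equation}
|b_i|\,\|W_{i+1}\|\leq2\|W_i\|\qquad\hbox{on }{\cal R}.\label{greedy}
\end{equation}
For $0\leq j\leq J$ put $\tau_j=\sigma^2\kappa^{4j}$. Let $i_j$ be the first index with $\min_{\cal R}\|W_i\|\geq e^{-\tau_j}$, so that $i_J\leq\dots\leq i_0$. For $i\leq i_j$ we have, on $\Delta_{R_1}$,
\begin{equation}
\|W-b_0\cdots b_{i-1}W_i\|\leq ie^{-\tau_j},\qquad\|W_i\|\leq1+ie^{-\tau_j}.\label{factor}
\end{equation}
Thus $\max_{\Delta_2}|b_0\cdots b_{i-1}|\geq e^{-CH}$ for $i\leq\min(i_0,\Theta^3)$. Each $|b_i|$ is at most $1-1/(C\Theta)$ on $\Delta_2$, so $i_0<\Theta^3$. By Harnack's inequality on $|z|<4$ and the pigeonhole principle, there is $j<J$ such that
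$$
B=\prod_{i_{j+1}\leq i<i_j}b_i\qquad\hbox{satisfies}\qquad|B|\geq e^{-CH/J}\hbox{ on }\Delta_2 .
$$
Put $\tau=\tau_j$. Note that $\sigma^2\leq\tau$ and $\tau\kappa^4\leq\sigma^3$.

By (B), the $A_i$ have at most $\Theta^C$ zeros in $\Delta_{R-1/(2H)}$. Choose $r\in[R-2/H,R_2]$ so that the circle $|z|=r$ has distance at least $\Theta^{-C}$ from them. Let $\Pi$ be $\Delta_r$ with the open discs of radius $e^{-\tau\kappa}$ about these zeros removed. We call these discs holes. On $\Pi$ we have $|A_i|\geq e^{-\tau\kappa^2}$. By Step 1 and the \L ojasiewicz inequality, for each $z\in\Pi$ there is $q(z)\in U$ at negligible distance from $\tilde g(z)$. It satisfies $\log|q(z)|\leq2\tau\kappa^2$.

Put $W_*=W_{i_{j+1}}$. By (\ref{greedy}), $\|W_*\|\geq2^{-i_0}e^{-\tau}|B|$ on $\cal R$. By (\ref{factor}), $W$ is a scalar multiple of $W_*$ up to an error $i_0e^{-\tau\kappa^4}$, whereas $\|W\|\geq e^{-C\tau\kappa^2}$ on $\Pi$. Cauchy's estimates give
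$$
\frac{\|W\wedge W'\|}{\|W\|^2}\leq\frac{\Theta^C}{\|W_*\|}+1\leq\frac{e^{2\tau}}{|B|}\qquad\hbox{on }\Pi\cap{\cal R}.
$$
On $\Pi\cap\Delta_4$ the left side is bounded, by (\ref{close}). Using also (B) on the circle, we obtain at $q(z)$
\begin{equation}
\lambda_S^\sharp\leq C(\tau-\log|B|)\ \hbox{ on }\Pi,\qquad\lambda_S^\flat\leq C\log\Theta,\ \ \lambda_D\leq\Theta^C\ \hbox{ on }|z|=r.\label{der}
\end{equation}

\head{Step 3. Almost holomorphic normal vector fields.}

Choose $z_1$ with $\Lambda^{-2}\leq|z_1|\leq2\Lambda^{-2}$, at distance at least $\Lambda^{-3}$ from the holes, such that $p=g(z_1)$ is a point of $U$ on no proper $k$-subvariety. The last condition excludes only countably many points. Since $|x(p)-x(f(0))|\leq1/\Lambda$, the point $p$ is good. By (\ref{close}) we may take $q(z_1)=p$.

Fix $i\leq n$ and $l$. Divide $P_l$ by a constant so that the largest coefficient of $P=P_l(p;\cdot)$ has modulus $1$. For $|\beta|\leq m$, the function $\xi^\beta P/\beta!$ is a polynomial in $\zeta$ of degree at most $Cm$, whose coefficients have total modulus at most $m^{Cm}$. Since $\omega_l\in N$, the curve $g$ is tangent to the foliation. By (\ref{osc}), this function vanishes along $g$ to order at least $M-m$ at $z_1$. Homogenize it and substitute the $A_i$. By (\ref{close}) and the classical Schwarz lemma on $\Delta_6$, the result is at most $m^{Cm}2^{-M}$ on $\Delta_2$. Now apply (A) and divide by the power of $A_0$. Since $M\geq m\sigma^5/C$, we get
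\begin{equation}
|\xi^\beta P(q(z))|/\beta!\leq\epsilon^{6m}\qquad(z\in\Pi,\ |\beta|\leq m).\label{small}
\end{equation}

Give each $\eta_\alpha$ the weight $\epsilon^2$ and $\eta_0$ the weight $\epsilon^3$. Let $\|\cdot\|_1$ and $\|\cdot\|$ be the corresponding weighted $\ell^1$ and $\ell^2$ norms on polynomials. Fix $z\in\Pi$ and put $q=q(z)$, ${\bf c}={\bf c}_l(p,q)$. Any fixed power of $m|q|$ is much smaller than $1/\epsilon$. Since $P$ is recovered from $\bf c$ by an affine substitution, $\|{\bf c}\|_1\geq\epsilon^{4m}$.

On the leaf through $q$, the variable $\eta_0$ is a power series in $\eta$ with no terms of degree less than $2$. Up to degree $m$ this series has $\ell^1$ norm at most $(m|q|)^C\epsilon^4\leq\epsilon^3$. Substituting it into $\bf c$ gives the Taylor series of $P$ along the leaf. Thus (\ref{small}) implies
$$
\|{\bf c}|_{\eta_0=0}\|_1\leq\epsilon^{5m}+\|{\bf c}-{\bf c}|_{\eta_0=0}\|_1 .
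$$
With ${\bf v}=\partial{\bf c}/\partial\eta_0$ we conclude that
\begin{equation}
\|{\bf c}\|\leq m^C\epsilon^3\|{\bf v}\|,\qquad\|{\bf v}\|\geq\epsilon^{4m}.\label{dom}
\end{equation}

Let $\bf u$ be the derivative of ${\bf c}_l(p,q)$ with respect to $p$ in the direction $\dot p_i$. Choose $\dot q_i$ so that $(\dot p_i,\dot q_i)$ is tame, taking $\dot q_i=\dot p_i$ when $z=z_1$. The chain rule gives
$$
d{\bf c}(\dot p_i,\dot q_i)={\bf u}+\omega_l(\dot q_i){\bf v}+\sum_\alpha dy_\alpha(\dot q_i)\frac{\partial{\bf c}}{\partial\eta_\alpha}+\sum_\alpha d\phi_{l\alpha}(\dot q_i)\,\eta_\alpha{\bf v}.
$$
The left side has norm at most $\Lambda\|{\bf c}\|$. Also $\|\partial{\bf c}/\partial\eta_\alpha\|\leq m\epsilon^{-2}\|{\bf c}\|$ and $\|\eta_\alpha{\bf v}\|=\epsilon^2\|{\bf v}\|$. By (\ref{dom}),
\begin{equation}
\|{\bf u}+\omega_l(\dot q_i){\bf v}\|\leq\epsilon^{2/3}\|{\bf v}\| .\label{res}
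\end{equation}

From now on evaluate $\bf u$ and $\bf v$ at $\tilde g(z)$ instead of $q(z)$. The change is negligible, and they become holomorphic functions on $\Pi$. Define
$$
\psi_{il}=-\langle{\bf u},{\bf v}\rangle/\|{\bf v}\|^2 .
$$
This number minimizes $\|{\bf u}+\psi{\bf v}\|$. It does not change if $\bf u$ and $\bf v$ are multiplied by $A_0^m$, which makes them holomorphic on $\Delta_{R_1}$. Do so. Since $\bar\partial\psi_{il}=-\langle{\bf u}+\psi_{il}{\bf v},{\bf v}'\rangle/\|{\bf v}\|^2$, inequality (\ref{res}) gives
$$
|\psi_{il}-\omega_l(\dot q_i)|\leq\epsilon^{1/2},\qquad|\bar\partial\psi_{il}|\leq\epsilon^{1/2}\|{\bf v}'\|/\|{\bf v}\|\qquad\hbox{on }\Pi .
$$
We have $\|{\bf v}\|\leq e^{m^2}$ on $\Delta_{R_1}$ and $\|{\bf v}(z_1)\|\geq e^{-m^2}$. Choose an orthonormal basis in which all components of ${\bf v}(z_1)$ are equal, and apply (B) to each component. This gives
\begin{equation}
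\int_\Pi|\bar\partial\psi_{il}|\frac{dA}{|z-z_1|}\leq m^C\epsilon^{1/2}.\label{dbar}
\end{equation}

\head{Step 4. Conclusion.}

Each $\gamma_j$ is a combination of forms $dx_I$, $I\subset\{1,\dots,n\}$. Fix $I=I_j$ with a nonzero coefficient. The number $\gamma_j((\dot q_i)_{i\in I})$ is a polynomial in the $\zeta(q)$ and the $\omega_l(\dot q_i)$. Let $\Psi_j$ be the same polynomial in $\tilde g$ and the $\psi_{il}$. The two differ by at most $\epsilon^{1/3}$, and $\|\gamma_j\|_S(q)\geq|q|^{-C}$. By (\ref{pair}),
$$
|\Psi_j|\leq m^C\|\gamma_j\|_S(q(z))\qquad\hbox{on }\Pi .
$$
At $z_1$ the number $\gamma_j((\dot p_i)_{i\in I})$ is the coefficient of $dx_I$. This is a fixed nonzero meromorphic function, and $|z_1|$ is of the order of $\Lambda^{-2}$. Hence $|\Psi_j(z_1)|\geq m^{-C}$. In the same way $|\Phi(\tilde g(z_1))|\geq m^{-C}$.

Let $\chi$ be holomorphic without zeros on $\Delta_r$, with $\log|\chi|=\lambda_D(\tilde g)$ on the circle. Then $-C\leq\log|\chi|\leq\Theta^C$ and $\log|\chi(z_1)|=\log|\chi(0)|+O(1)$. If $h\wedge{\bf f}=0$, then $\log|\chi(0)|=m(r,f,D)+O(1)$. With a large fixed integer $C_2$ put
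$$
V=B^{C_2}\,\chi^a\,h_0^{at}\,\Phi(\tilde g)\prod_j\Psi_j\cdot\frac h{h_0}.
$$
We have $|h_0|e^\lambda\leq C$. So (\ref{main}) and (\ref{der}) give
$$
\|V\|\leq e^{C\tau}\ \hbox{ on }\Pi,\qquad\|V\|\leq m^C\ \hbox{ on }|z|=r.
$$
On the other hand,
\begin{equation}
\log\|V(z_1)\|\geq a\log|\chi(0)|+at\log|h_0(z_1)|-CH/J-C\log m .\label{low}
\end{equation}

Let $V^*$ be the Cauchy integral of $V$ over $|z|=r$. Then $\|V^*\|\leq m^{C_3}$ on $\Delta_{R-3/H}$, for a constant $C_3$. Apply the Cauchy--Pompeiu formula on $\Pi$. The holes have total perimeter at most $\Theta^Ce^{-\tau\kappa}$, and $\bar\partial V$ is controlled by (\ref{dbar}) up to a factor $e^{C\tau\kappa^2}$. Hence
$$
\|V^*(z_1)-V(z_1)\|\leq e^{-\tau},\qquad\int_{\Pi\cap\Delta_2}\|V^*-V\|\,dA\leq e^{-\tau}.
$$
Since $\log m\leq Cc\theta H$, we can choose $c$, independently of $\theta$, and then $J$, so that all losses $CH/J+C\log m$ are at most $\theta H$. The bound $\|V(z_1)\|\leq m^{C_3}+1$ and (\ref{low}) now give (ii).

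Suppose that $at=0$, and put $h^*=m^{-C_3}V^*$. By (\ref{low}), $\|h^*(z_1)\|\geq e^{-\theta H}$. By (\ref{close}), $V\wedge{\bf f}$ is negligible on $\Pi\cap\Delta_2$. The holes have area less than $e^{-\tau}$. Hence $\int_{\Delta_2}\|h^*\wedge{\bf f}\|\,dA\leq Ce^{-\tau}$, and $\|h^*\wedge{\bf f}\|\leq e^{-\sigma}$ on $\Delta_1$. Thus $h^*$ is an approximate lift of size $\theta H$, which proves (i). Q.E.D.

\sect{\S7. Proof of the Main Theorem}

After a translation we may assume $f(0)\notin E$. If $f$ is rational, replace it by $f(e^z-1)$. This does not decrease the left side of the asserted inequality. So we may assume that $T(r)=T(r,f,L)$ satisfies $T(r)/\log r\to\infty$. The assertion is homogeneous in $L$ and depends only on its numerical class. We may therefore take $L$ very ample and defined over $k$.

Let $t\geq0$ be rational with $K_X+tL$ big, and let $a$ be given by Proposition 3. We show that $at>0$ and that the lower limit is at most $t$. This proves the theorem. In particular, when $K_X$ is big we may take $t=0$, and then no such curve exists.

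Suppose that $at=0$, and fix a small $\theta$. For large $R$, a constant multiple of $\bf f$ is an approximate lift on $\Delta_R$ of some size $H\geq C_\theta\log R$. Apply Proposition 5(i) repeatedly until the size drops below $C_\theta\log R$. The sizes decrease geometrically, so the total loss of radius is less than $1$. We obtain an approximate lift $h$ on $\Delta_{R-1}$ of size $H$, with
$$
\theta C_\theta\log R\leq H\leq C_\theta\log R .
$$
By Picard's theorem there is a linear form $\ell$ such that $\ell({\bf f})\not\equiv0$ has infinitely many zeros. Fix $\rho>2$, and let $n(\rho)$ be the number of these zeros in $\Delta_\rho$. On $\Delta_{2\rho}$ we have $h=\varphi{\bf f}+O(\exp(-e^{cH}/C_\rho))$, where $\varphi$ is bounded and $\max_{\Delta_1}|\varphi|\geq e^{-H}/C$. For large $R$ there is a circle of radius between $\rho$ and $\rho+1$ on which $|\varphi\,\ell({\bf f})|\geq e^{-H^2}$. By Rouch\'e's theorem, $\ell(h)$ has at least $n(\rho)$ zeros in $\Delta_{\rho+1}$. Since $\max_{\Delta_2}|\ell(h)|\geq e^{-H}/C$, Jensen's formula gives
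$$
n(\rho)\bigl(\log R-O_\rho(1)\bigr)\leq H+O(1)\leq C_\theta\log R+O(1).
$$
Letting $R\to\infty$ we get $n(\rho)\leq C_\theta$ for every $\rho$, a contradiction.

Hence $at>0$. Fix a small $\theta$. By Borel's growth lemma there are arbitrarily large $\rho$ such that $R=\rho+1/T(\rho)$ satisfies $T(R)\leq(1+\theta)T(\rho)$. Divide $\bf f$ by a holomorphic function without zeros to get $h$ with $\|h\|=1$ on $|z|=R$. Then $-\log\|h\|$ is the Green potential of the area of $f$, and it equals $(1+o(1))T(R)$ on $\Delta_1$. So $h$ is an approximate lift of size $H=2T(R)$. Since $f_0(0)\neq0$, Proposition 5(ii) gives a radius $r\in[\rho,R]$ with
$$
m(r,f,D)\leq(t+2\theta+o(1))\,T(R)\leq(t+2\theta+o(1))(1+\theta)\,T(r).
$$
As $\theta$ is arbitrary, the lower limit is at most $t$. Q.E.D.

\head{Proof of the Corollaries.} If $K_X$ is big, the infimum in the Main Theorem is negative, so every entire curve lies in $E$. If $D$ is ample and $K_X+D$ is big, the infimum for $L={\cal O}(D)$ is less than $1$, whereas a curve which omits $D$ has defect $1$. This proves Corollary 1. For Corollary 2 take $L={\cal O}(1)$, for which the infimum is $n+1$. For Corollary 3 take $L={\cal O}(D)$, for which it is at most $0$. Q.E.D.

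\sect{References}

{\parindent=0pt\parskip=\medskipamount
[ADK13] D. Abramovich, J. Denef and K. Karu, Weak toroidalization over non-closed fields, Manuscripta Math. {\bf 142} (2013), 257--271.

[AMP95] E. Aranda-Bricaire, C. H. Moog and J.-B. Pomet, A linear algebraic framework for dynamic feedback linearization, IEEE Trans. Automat. Control {\bf 40} (1995), 127--132.

[BPR06] S. Basu, R. Pollack and M.-F. Roy, {\it Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

[BDHS24] I. Ben Yaacov, P. Destic, E. Hrushovski and M. Szachniewicz, Globally valued fields: foundations, preprint, 2024.

[BM16] F. Bogomolov and M. McQuillan, Rational curves on foliated varieties, in {\it Foliation Theory in Algebraic Geometry}, Springer, 2016, 21--51.

[Bo01] J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES {\bf 93} (2001), 161--221.

[Br10] M. Brunella, Uniformisation of foliations by curves, in {\it Holomorphic Dynamical Systems}, Lecture Notes in Math. {\bf 1998}, Springer, 2010, 105--163.

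[CP19] F. Campana and M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES {\bf 129} (2019), 1--49.

[CG72] J. Carlson and P. Griffiths, A defect relation for equidimensional holomorphic mappings between algebraic varieties, Ann. of Math. {\bf 95} (1972), 557--584.

[De11] J.-P. Demailly, Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture, Pure Appl. Math. Q. {\bf 7} (2011), 1165--1207.

[GKP16] D. Greb, S. Kebekus and T. Peternell, Movable curves and semistable sheaves, Int. Math. Res. Not. (2016), 536--570.

[GG79] M. Green and P. Griffiths, Two applications of algebraic geometry to entire holomorphic mappings, in {\it The Chern Symposium 1979}, Springer, 1980, 41--74.

[Gr72] P. Griffiths, Holomorphic mappings: survey of some results and discussion of open problems, Bull. Amer. Math. Soc. {\bf 78} (1972), 374--382.

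[GHX26a] B. Guo, L. Hou and S.-Y. Xie, Kobayashi hyperbolicity conjecture, arXiv:2612.13488.

[GHX26b] B. Guo, L. Hou and S.-Y. Xie, Entire curves on surfaces of log general type, arXiv:2612.24584.

[GHX26c] B. Guo, L. Hou and S.-Y. Xie, A sharp second main theorem for entire curves on surfaces, arXiv:2612.40979.

[HVX19] D. T. Huynh, D.-V. Vu and S.-Y. Xie, Entire holomorphic curves into projective spaces intersecting a generic hypersurface of high degree, Ann. Inst. Fourier {\bf 69} (2019), 653--671.

[KO75] S. Kobayashi and T. Ochiai, Meromorphic mappings onto compact complex spaces of general type, Invent. Math. {\bf 31} (1975), 7--16.

[McQ98] M. McQuillan, Diophantine approximations and foliations, Publ. Math. IH\'ES {\bf 87} (1998), 121--174.

[NWY08] J. Noguchi, J. Winkelmann and K. Yamanoi, The second main theorem for holomorphic curves into semi-abelian varieties II, Forum Math. {\bf 20} (2008), 469--503.

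[OA26] OpenAI, Vojta's conjecture and strong Bombieri--Lang, preprint, December 2026.

[Ru09] M. Ru, Holomorphic curves into algebraic varieties, Ann. of Math. {\bf 169} (2009), 255--267.

[SY97] Y.-T. Siu and S.-K. Yeung, Defects for ample divisors of abelian varieties, Schwarz lemma, and hyperbolic hypersurfaces of low degrees, Amer. J. Math. {\bf 119} (1997), 1139--1172.

[Yo83] Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, Math. Ann. {\bf 264} (1983), 495--515.
\par}

\end{document}
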